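\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,esint}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\epsilon}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\heat}{\left(\frac{\partial}{\partial t}-\Delta\right)}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Almost flat manifolds and a gap theorem]
{On almost flat manifolds and a gap theorem under average curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Gromov's theorem on almost flat manifolds remains true if the
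curvature is only small in $L^1$. Namely, a closed manifold with diameter at
most $1$, sectional curvature at least $-\Lambda$ and sufficiently small
average of $|\Rm|$ is diffeomorphic to an infranilmanifold. No lower bound on
the volume of the manifold or of its covers is assumed. The exponent $1$ is
optimal, and a bound on the Ricci curvature cannot replace the bound on the
sectional curvature. We also obtain a Riemannian counterpart of Ni's optimal
gap theorem: a complete manifold with nonnegative sectional curvature is flat
if the average of its scalar curvature over $B(x_0,r)$ is $o(r^{-2})$. A count
of geodesics of index zero and one produces almost Euclidean charts, which
need not be injective. The Ricci flow is then estimated in these charts by the
local maximum principle of Lee and Tam \cite{LT}.
\end{abstract}

\maketitle

\section{introduction}

The theorem of Gromov \cite{Gromov} and Ruh \cite{Ruh} reads as follows:
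{\it There is $\e(n)>0$ such that a closed Riemannian manifold $M^n$ whose
sectional curvature satisfies $|K|\diam(M)^2\le\e(n)$ is diffeomorphic to an
infranilmanifold.} It is a basic problem to decide how far the pointwise bound
can be weakened, and in particular whether an integral bound is enough. The
difficulty is that $M$ may be arbitrarily collapsed. The conclusion is known
to hold in the following cases:
\begin{enumerate}
\item[(i)] The Ricci curvature is almost nonnegative and the universal cover
is noncollapsed. This is due to Huang-Kong-Rong-Xu \cite{HKRX}.
\item[(ii)] $C_S^2\|\Rm\|_{L^{n/2}}$ is small, where $C_S$ is the Sobolev
constant. This is due to Chen-Wei-Ye \cite{CWY}.
\item[(iii)] The curvature is almost nonnegative in a suitable sense, and
$\int_0^{\diam(M)}r\fint_{B(x,r)}|\Rm|\,dr$ is small for every $x$. This is
due to Chan-Lee \cite{CL}.
\end{enumerate}
Here $\fint$ denotes the average with respect to the Riemannian volume. The
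hypotheses in (ii) and (iii) directly prevent the curvature from
concentrating at any point and scale, and (i) rules out collapse on the cover
by assumption. The smallness of the single number $\fint_M|\Rm|$ gives no such
information a priori. Our main result is that it suffices under an arbitrary
lower bound on the sectional curvature.

\begin{thm}\label{t-flat}
For $n\ge2$ and $\Lambda>0$ there is $\e(n,\Lambda)>0$ such that every closed
Riemannian manifold $(M^n,g)$ with
$$
\diam(M)\le1,\qquad K\ge-\Lambda,\qquad \fint_M|\Rm|\le\e
$$
is diffeomorphic to an infranilmanifold.
\end{thm}

Let $S$ be the scalar curvature. If $K\ge-\e$, then
$|\Rm|\le C(n)(S+n^2\e)$. Hence we have the following dichotomy for almost
nonnegatively curved manifolds.

\begin{cor}\label{c-scalar}
There is $\e(n)>0$ such that a closed manifold $(M^n,g)$ with
$\diam(M)\le1$ and $K\ge-\e$ either is diffeomorphic to an infranilmanifold
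or satisfies $\fint_MS>\e$.
\end{cor}

\begin{rem}
Theorem \ref{t-flat} is sharp in two respects. Smoothings of the boundary of a
cube have $K\ge0$ and $\fint K^p\to0$ for every $0<p<1$, so the exponent
cannot be lowered. Ricci flat metrics on the K3 surface which degenerate to
$T^4/\{\pm1\}$ have bounded diameter and $\fint|\Rm|\to0$, so $K\ge-\Lambda$
cannot be replaced even by the vanishing of the Ricci curvature.
\end{rem}

The corresponding problem for noncompact manifolds is the gap problem: how
fast can a nonnegative curvature decay without vanishing? Under pointwise
decay this was studied by Greene-Wu \cite{GW}, Eschenburg-Schroeder-Strake
\cite{ESS} and Drees \cite{Drees}. Ni \cite{Ni} proved that a complete
K\"ahler manifold with nonnegative bisectional curvature is flat if
$\fint_{B(x_0,r)}S=o(r^{-2})$ for one point $x_0$. In the Riemannian case,
Chan-Lee \cite{CL} proved flatness when the complex sectional curvature is
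nonnegative and $\int_0^\infty r\fint_{B(x,r)}S\,dr$ is small uniformly in
$x$. As far as we know, it has remained open whether Ni's decay condition
suffices in the Riemannian case, even for nonnegative curvature operator,
unless the dimension or the volume growth is restricted. We show that it does.

\begin{thm}\label{t-gap}
Let $(M^n,g)$ be a complete Riemannian manifold with $K\ge0$. If
$$
\liminf_{r\to\infty}\ r^2\fint_{B(x_0,r)}S=0
$$
for some $x_0\in M$, then $g$ is flat.
\end{thm}

Convex cones with a rounded tip show that the lower limit can be any small
positive number on a nonflat manifold.

Theorem \ref{t-flat} comes from an existence theorem for the Ricci flow in
which collapsing is allowed.

\begin{thm}\label{t-flow}
For $n\ge2$ and $\alpha,\Lambda>0$ there are $\e(n,\alpha,\Lambda)>0$ and
$T(n,\alpha)>0$ with the following property. If $(M^n,g_0)$ is complete,
$K\ge-\Lambda$ and $\fint_{B(x,1)}|\Rm|\le\e$ for all $x$, then there is a
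complete Ricci flow $g(t)$ on $M\times[0,T]$ with $g(0)=g_0$ and
$|\Rm(g(t))|\le\alpha/t$.
\end{thm}

The proofs have two parts. In the first we count geodesics. Under a lower
bound on $K$, the Jacobian of the exponential map along a geodesic of index
one is bounded {\it linearly} by the integral of $|\Rm|$ along it. So such
geodesics are rare, and by Morse theory there are almost as many short
homotopy classes of paths as in a flat manifold. These classes form an
incomplete, almost Euclidean manifold lying over $M$. Theorem \ref{t-gap}
follows at this stage. Short homotopies go back to Gromov \cite{Gromov,BK},
counting geodesics by the Jacobian to Berger-Bott \cite{BB}, and averaging
curvature along the geodesic flow to Berger and Green \cite{Green}.

In the second part we follow Lee-Tam \cite{LT}. The manifold found in the
first part is not a covering space, and the lift of the Ricci flow to it is
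incomplete. Thus the pseudolocality theorems for complete flows
\cite{Perelman,TW,HP} do not apply. The key idea of \cite{LT} is that a sign
condition can be preserved locally, up to an error $\exp(-t^{-\beta})$, even
if the equation has a potential which is not integrable at $t=0$. They use it
for the bisectional curvature. We use it for the distortion of coordinates
which evolve by the heat equation. Their conformal completion of an exhaustion
then handles noncompact $M$.

Section 2 contains the construction of the charts and the proof of Theorem
\ref{t-gap}. The local curvature estimate is obtained in section 3. Theorems
\ref{t-flow} and \ref{t-flat} are proved in section 4.

\section{almost Euclidean charts}

Let $D_s$ be the open ball of radius $s$ about the origin in $(\R^n,g_E)$, and
let $\omega_n$ be the volume of $D_1$. By an {\it $\eta$-chart of radius $s$
at $x\in M$} we mean a smooth map $\Phi:D_s\to M$ such that $\Phi(0)=x$ and
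$$
(1+\eta)^{-1}g_E\le\Phi^*g\le(1+\eta)g_E.
$$
It is a local diffeomorphism, but it need not be injective. Charts of this
kind, with stronger norms, appear in Petersen-Wei-Ye \cite{PWY}.

\begin{thm}\label{t-chart}
Let $c_0=1/30000$. For $n\ge2$ and $\Lambda,\eta>0$ there is
$\e(n,\Lambda,\eta)>0$ such that the following holds. Let $(M^n,g)$ be
complete, $x\in M$ and $r>0$. Suppose
\begin{enumerate}
\item[(i)] $K\ge-\Lambda r^{-2}$ on $B(x,r)$; and
\item[(ii)] $\fint_{B(x,r)}|\Rm|\le\e r^{-2}$.
\end{enumerate}
Then there is an $\eta$-chart of radius $c_0r$ at $x$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{t-gap}]
Fix $x\in M$ and $0<\eta<1$. Since $K\ge0$, we have $|\Rm|\le C(n)S$. By volume
doubling there are $r_i\to\infty$ with $r_i^2\fint_{B(x,r_i)}|\Rm|\to0$. So
there are $\eta$-charts $\Phi$ at $x$ of arbitrarily large radius $s$. In
$(D_s,\Phi^*g)$ the geodesic ball of radius $s/2$ about $0$ is relatively
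compact and has volume at least $(1+\eta)^{-n}\omega_n(s/2)^n$. Let $r$ be less
than the injectivity radius at $x$, and take $s>2r$. Then $\Phi$ maps the
geodesic ball of radius $r$ about $0$ isometrically onto $B(x,r)$. The
Bishop-Gromov inequality gives
$\vol B(x,r)\ge(1+\eta)^{-n}\omega_nr^n$. Letting $\eta\to0$, we are in the
equality case of Bishop's inequality, and $B(x,r)$ is flat.
\end{proof}

The proof of Theorem \ref{t-chart} starts from an estimate for the Jacobi
equation. The lower curvature bound is essential in part (iii).

\begin{lma}\label{l-jacobi}
Let $P(t)$, $t\in[0,1]$, be a smooth family of symmetric $n\times n$ matrices
with $P\ge-\kappa I$, $\kappa>0$. Let $Y''+PY=0$, $Y(0)=0$, $Y'(0)=I$. Put
$$
J=\det Y(1),\qquad\tau=\int_0^1|P|\,dt,
$$
where $|\cdot|$ is the operator norm. Let $\ind$ be the index of the form
$\int_0^1(|V'|^2-\la PV,V\ra)\,dt$ on $H^1_0([0,1],\R^n)$. Then for some
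$C=C(n,\kappa)$:
\begin{enumerate}
\item[(i)] if $\tau\le\frac12$, then $\ind=0$ and $|Y(1)-I|\le2\tau$;
\item[(ii)] if $\ind=0$, then $J\ge0$ and $|J-1|\le C\tau$;
\item[(iii)] if $\ind=1$, then $|J|\le C\tau$.
\end{enumerate}
\end{lma}

\begin{proof}
Part (i) follows from $\sup|V|^2\le\int_0^1|V'|^2$ and
$Y(t)=tI-\int_0^t(t-s)P(s)Y(s)\,ds$.

Let $Q=P+\kappa I\ge0$. For small real $z$ let $\Gamma_z$ be the Dirichlet Green
operator of $L_z=-\frac{d^2}{dt^2}+\kappa-zQ$. The operator
$\mathcal T=Q^{1/2}\Gamma_0Q^{1/2}$ is nonnegative and has a continuous kernel.
Its eigenvalues $\mu_1\ge\mu_2\ge\dots\ge0$ therefore satisfy
\begin{equation}\label{e-trace}
\sum_i\mu_i=\int_0^1\tr\big(\Gamma_0(t,t)Q(t)\big)\,dt\le n(\kappa+\tau).
\end{equation}
The nonzero $\mu_i$ are also the nonzero eigenvalues of
$\Gamma_0^{1/2}Q\Gamma_0^{1/2}$, so $\ind$ is the number of $\mu_i$ greater
than $1$. We have the Gelfand-Yaglom formula \cite{GY}
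\begin{equation}\label{e-GY}
J=\Big(\frac{\sinh\sqrt\kappa}{\sqrt\kappa}\Big)^n\prod_i(1-\mu_i).
\end{equation}
To check it, let $Y_z,Z_z$ solve $L_zY_z=L_zZ_z=0$ with $Y_z(0)=Z_z(1)=0$ and
$Y_z'(0)=-Z_z'(1)=I$. Variation of constants gives
$$
\Gamma_z(t,t)=Y_z(t)Y_z(1)^{-1}Z_z(t)^T,\qquad
\partial_zY_z(1)=-\int_0^1Z_z^TQY_z\,dt.
$$
Hence for small $z$,
$$
\partial_z\log\det Y_z(1)=-\int_0^1\tr\big(\Gamma_z(t,t)Q(t)\big)\,dt
=-\tr\big(\mathcal T(1-z\mathcal T)^{-1}\big).
$$
So the entire functions $\det Y_z(1)$ and $\det Y_0(1)\prod_i(1-z\mu_i)$ agree,
and $z=1$ gives \eqref{e-GY}.

If $\ind=0$, all factors $1-\mu_i$ lie in $[0,1]$, so $0\le J\le C$. Together
with (i) this proves (ii). If $\ind=1$, all factors except the first lie in
$[0,1]$. Then $|J|\le C\mu_1\le Cn(\kappa+\tau)$ by \eqref{e-trace}. Since
$\tau>\frac12$ in this case, (iii) follows.
\end{proof}

By scaling we may take $r=15$ in Theorem \ref{t-chart}. For the rest of this
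section we consider a sequence $(M_j,g_j,x_j)$ of complete manifolds with
$$
K\ge-\Lambda\ \text{ on }B(x_j,15),\qquad
\e_j:=j^{-1}+\fint_{B(x_j,15)}|\Rm|\to0.
$$
It suffices to find an $\eta$-chart of radius $1/2000$ at $x_j$ for large $j$.
We usually omit the index $j$. The constants $C$ depend only on $n$ and
$\Lambda$, and $o(1)$ refers to $j\to\infty$.

For a tangent vector $v$ with $|v|<13$ based in $B(x,1)$, let
$\gamma_v(t)=\exp(tv)$. Lemma \ref{l-jacobi} applies to
$P=R(\cdot,\gamma_v')\gamma_v'$, written in a parallel frame, with
$\kappa=169\Lambda$. This defines $\tau(v)$, $J(v)$ and $\ind(v)$. The matrix
$Y(1)$ represents the differential of the exponential map at $v$, and
$\ind(v)$ is the Morse index of $\gamma_v$. As the geodesic flow preserves the
Liouville measure, for $0<s\le1$ we have
$$
\fint_{B(x,s)}\int_{v\in T_pM,\,|v|<13}\tau(v)\,dv\,dp
\le\frac{C}{\vol B(x,s)}\int_{B(x,15)}|\Rm|\le Cs^{-n}\e_j.
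$$
Taking $s=\e_j^{1/(2n)}$, we find a point $p=p_j$ such that
\begin{equation}\label{e-good}
d(p,x)=o(1),\qquad\int_{D_{13}}\tau(v)\,dv=o(1).
\end{equation}
Here and below $T_pM$ is identified with $\R^n$.

Let $n_k(y,s)$ be the number of geodesics from $p$ to $y$ with index $k$ and
length less than $s$. The area formula, Lemma \ref{l-jacobi} and
\eqref{e-good} give
\begin{equation}\label{e-count}
\int_Mn_0(y,1)\,dy=\omega_n+o(1),\qquad\int_Mn_1(y,13)\,dy=o(1).
\end{equation}

For rectifiable paths from $p$ to $y$, write $\gamma\sim_\ell\gamma'$ if they are
homotopic with fixed endpoints through paths of length less than $\ell$. We
call the equivalence classes {\it $\ell$-classes}. Let $N(y;s,\ell)$ be the
number of $\ell$-classes which contain a path of length less than $s$.
Concatenation is denoted by $*$, and the reverse of $\gamma$ by $\bar\gamma$.

\begin{lma}\label{l-morse}
For almost every $y$ and all $0<s\le\ell\le13$,
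$$
n_0(y,s)-n_1(y,13)\le N(y;s,\ell)\le n_0(y,s).
$$
\end{lma}

\begin{proof}
Let $y$ be a regular value of $\exp_p$. Then the energy
$\mathcal E(\gamma)=\int_0^1|\gamma'|^2$ on paths from $p$ to $y$ has only
nondegenerate critical points, finitely many below each level. The
$\ell$-classes correspond to the components of $\{\mathcal E<\ell^2\}$. Indeed, a
homotopy can be replaced by a continuous family of broken geodesics without
increasing lengths, and these can be parametrized almost proportionally to arc
length. As the level rises, a component is created at each geodesic of index
zero, at most two components are joined at each geodesic of index one, and the
set of components does not change otherwise \cite[\S\S16--17]{Milnor}. So the
$n_0(y,s)$ local minima below the level $s^2$ lie in at least
$n_0(y,s)-n_1(y,\ell)$ different $\ell$-classes. Conversely, every class counted
by $N(y;s,\ell)$ contains one of these minima.
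\end{proof}

Next we show that allowing longer homotopies does not identify more short
paths.

\begin{lma}\label{l-stable}
Let $j$ be large. If $\gamma,\gamma'$ are paths from $p$ of length less than $2$
and $\gamma\sim_{10}\gamma'$, then $\gamma\sim_8\gamma'$.
\end{lma}

\begin{proof}
The loop $\sigma=\gamma*\bar\gamma'$ has length less than $4$, and
$\sigma\sim_{12}p$, where $p$ stands for the constant loop. It is enough to show
that $\sigma\sim_6p$, because then $\gamma\sim_6\sigma*\gamma'\sim_8\gamma'$.

Suppose this fails. Let $c$ be any path of length less than $1$ from $p$ to a
point $y$. Then $\sigma*c\sim_{13}c$. On the other hand $\sigma*c\not\sim_5c$,
since otherwise $\sigma\sim_6\sigma*c*\bar c\sim_6c*\bar c\sim_6p$. Thus each
$13$-class counted by $N(y;1,13)$ contains at least two $5$-classes, and
$$
N(y;5,13)+N(y;1,13)\le N(y;5,5).
$$
By Lemma \ref{l-morse}, $n_0(y,1)\le2n_1(y,13)$ for almost every $y$. For large
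$j$ this contradicts \eqref{e-count}.
\end{proof}

\begin{lma}\label{l-cover}
For large $j$ there are a Riemannian manifold $\hat M$, a point $\hat p$ and a
local isometry $\pi:\hat M\to M$ with $\pi(\hat p)=p$ such that:
\begin{enumerate}
\item[(i)] $\hat M=B(\hat p,1)$, the map $E=\exp_{\hat p}$ is defined on $D_1$,
and the closed balls about $\hat p$ of radius less than $1$ are compact;
\item[(ii)] $\vol(\hat M)\ge\omega_n-o(1)$.
\end{enumerate}
\end{lma}

\begin{proof}
Let $\hat M$ be the set of $8$-classes $[\gamma]$ of paths $\gamma$ from $p$ of
length $|\gamma|<1$, and let $\pi[\gamma]$ be the endpoint of $\gamma$. If
$\gamma,\gamma'$ are such paths ending at $y$, and $c$ is a path from $y$ with
$|c|<1$, then
\begin{equation}\label{e-extend}
\gamma\sim_8\gamma'\iff\gamma*c\sim_8\gamma'*c.
\end{equation}
Indeed, appending $c$ or $\bar c$ gives each implication with $\sim_9$ in the
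conclusion, and Lemma \ref{l-stable} applies.

We now repeat the construction of the universal cover. For a convex ball $U$
about $y$ of radius less than $1-|\gamma|$, put
$U_\gamma=\{[\gamma*c_z]:z\in U\}$, where $c_z$ is the radial geodesic from $y$
to $z$. A geodesic triangle in $U$ can be contracted through short paths. By
this and \eqref{e-extend}, the sets $U_\gamma$ form a basis of a topology in
which $\pi:U_\gamma\to U$ is a homeomorphism. By \eqref{e-extend} again,
$U_\gamma\cap U_{\gamma'}=\emptyset$ if $[\gamma]\ne[\gamma']$. So $\hat M$ is a
Hausdorff manifold. Give it the metric $\pi^*g$, and let $\hat p$ be the class of
the constant path.

Every path $\gamma$ from $p$ with $|\gamma|<1$ lifts to a path from $\hat p$ to
$[\gamma]$. Hence $\hat M=B(\hat p,1)$ and $E$ is defined on $D_1$. The
compactness in (i) follows from the proof of the Hopf-Rinow theorem. Finally,
$\pi^{-1}(y)$ has $N(y;1,8)$ elements, so (ii) follows from Lemma
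\ref{l-morse} and \eqref{e-count}.
\end{proof}

We have $K\ge-\Lambda$ on $\hat M$. The comparison theorems of Bishop and
Toponogov will be used only within $B(\hat p,\frac12)$, where their usual proofs
apply by (i). Let $\Sigma\subset D_1$ be the open set of vectors $v$ such that
$t\mapsto E(tv)$ is minimizing beyond $t=1$. Then $E$ maps $\Sigma$
diffeomorphically onto a dense set of full measure, with Jacobian $J$, and
$\ind=0$ on $\Sigma$. Lemma \ref{l-jacobi}(ii), \eqref{e-good} and Lemma
\ref{l-cover}(ii) give
\begin{equation}\label{e-sigma}
\int_\Sigma|J-1|\,dv=o(1),\qquad\vol(D_1\setminus\Sigma)=o(1).
\end{equation}

\begin{lma}\label{l-GH}
Uniformly for $v,w\in\Sigma\cap D_{1/100}$, we have
$d(E(v),E(w))=|v-w|+o(1)$.
\end{lma}

\begin{proof}
By Toponogov's hinge comparison, $d_j(v,w)=d(E(v),E(w))$ is $C$-Lipschitz for
$v,w\in\Sigma\cap D_{1/10}$. Extend it to a $C$-Lipschitz function on
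$D_{1/10}\times D_{1/10}$. Let $d_\infty$ be the uniform limit of any convergent
subsequence. It is a pseudometric, because $\Sigma$ becomes dense by
\eqref{e-sigma}. We must show that $d_\infty(v,w)=|v-w|$ on $D_{1/100}$.

For $w\in\Sigma$, Lemma \ref{l-jacobi}(i) gives $|\nabla_vd_j(v,w)|\le1+2\tau(v)$
for almost every $v\in\Sigma$ with $\tau(v)\le\frac12$. By \eqref{e-good} and
\eqref{e-sigma}, $(|\nabla_vd_j|-1)_+\to0$ in $L^1$. Therefore
\begin{equation}\label{e-upper}
d_\infty(v,w)\le|v-w|.
\end{equation}

Bishop's inequality on $\hat M$ and \eqref{e-sigma} show that for
$s\le\frac1{10}$,
\begin{equation}\label{e-bishop}
\vol\{z\in D_{1/10}:d_\infty(v,z)<s\}\le\omega_ns^n(1+Cs^2).
\end{equation}
Fix $0<\beta<1$. Suppose $v,w\in D_{1/20}$, $0<\delta<\frac1{40}$,
$d_\infty(v,w)\le\delta$ and $|v-w|>(1+\beta)\delta$. By \eqref{e-upper}, the set in
\eqref{e-bishop} with $s=2\delta$ contains $v+D_{2\delta}$ and $w+D_\delta$. The
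second ball contains a ball of radius $\beta\delta/2$ disjoint from the first.
Hence $\beta^n\le C\delta^2$. So for all sufficiently small $\delta$,
\begin{equation}\label{e-lower}
d_\infty(v,w)\le\delta\ \Longrightarrow\ |v-w|\le(1+\beta)\delta.
\end{equation}

Now let $v,w\in D_{1/100}$. Divide minimal geodesics in $\hat M$ into $m$ equal
parts and pass to the limit. We obtain $v=v_0,v_1,\dots,v_m=w$ in $D_{1/20}$
with $d_\infty(v_i,v_{i+1})=d_\infty(v,w)/m$. For large $m$, \eqref{e-lower} gives
$|v-w|\le(1+\beta)d_\infty(v,w)$. Let $\beta\to0$.
\end{proof}

The remaining step is the usual construction of coordinates from distance
functions, see \cite{OSY,BGP}.

\begin{proof}[Proof of Theorem \ref{t-chart}]
By Lemma \ref{l-GH}, $B(\hat p_j,\frac1{100})$ converges to $D_{1/100}$ in the
Gromov-Hausdorff sense. Put $b=10^{-3}$. Let $z_j,a_j,a_j'\in B(\hat p_j,2b)$
converge to $z,a,a'\in\R^n$, with $a,a'\ne z$. We claim that the angle at $z_j$
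between any minimal geodesics to $a_j$ and $a_j'$ converges to $\angle aza'$.
Apply Toponogov's theorem to the initial pieces of length $s$ of these
geodesics. Letting $j\to\infty$ and then $s\to0$ shows that the lower limit of the
angle is at least $\angle aza'$. The same holds for the pairs $(a,2z-a)$ and
$(a',2z-a)$. The three angles between three vectors have sum at most $2\pi$, so
the claim follows. If $\xi_z(a)$ denotes the initial velocity of any minimal
geodesic $[0,1]\to\hat M$ from $z$ to $a$, we conclude that
\begin{equation}\label{e-angle}
\la\xi_{z_j}(a_j),\xi_{z_j}(a_j')\ra\to\la a-z,a'-z\ra.
\end{equation}
This also holds if $a=z$ or $a'=z$.

Choose $q_0,\dots,q_n\in\hat M$ converging to $0,be_1,\dots,be_n$, where
$e_1,\dots,e_n$ is the standard basis. On $B(\hat p,b)$ define
$$
\varphi_i(z)=\fint_{B(q_i,1/j)}d^2(z,a)\,da,\qquad
F^i=\frac{\varphi_0-\varphi_i}{2b}.
$$
Since cut loci have measure zero, $\varphi_i$ is $C^1$ and
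$\nabla\varphi_i(z)=-2\fint\xi_z(a)\,da$. By \eqref{e-angle},
$\la\nabla F^i,\nabla F^k\ra\to\delta_{ik}$ uniformly on $B(\hat p,b)$. After a
$C^1$ approximation we may assume that $F=(F^1,\dots,F^n)$ is smooth.

By \eqref{e-good} there is $\hat x\in\pi^{-1}(x)$ with $d(\hat x,\hat p)=o(1)$. For
large $j$, each radial segment of $F(\hat x)+D_{b/2}$ lifts under $F$ to a path
from $\hat x$ of length less than $3b/4$. The endpoints of the lifts define a
smooth right inverse of $F$ on $F(\hat x)+D_{b/2}$. Composing it with $\pi$ gives
an $\eta$-chart of radius $b/2=1/2000$ at $x$.
\end{proof}

\section{a local curvature estimate}

For a Ricci flow $\partial_tg=-2\operatorname{Ric}$, we write $d_t$ and
$B_t(x,r)$ for the distance and the geodesic balls of $g(t)$. Unless stated
otherwise, constants in this section depend only on $n$. The flow in the next
theorem is not complete, and no condition is imposed at the boundary.

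\begin{thm}\label{t-local}
There are $C_0,A_0,\eta_0>0$ such that the following holds. Let $A\ge A_0$ and
$0<\eta\le\eta_0$, and let $g(t)$ be a smooth Ricci flow on
$\overline{D_A}\times[0,1]$. Suppose
\begin{enumerate}
\item[(i)] $(1+\eta)^{-1}g_E\le g(0)\le(1+\eta)g_E$; and
\item[(ii)] $|\Rm(g(t))|\le1/t$ for $t>0$.
\end{enumerate}
Then
$$
|\Rm|(0,1)\le C_0\big(\eta+e^{-\sqrt A/8}\big)^{\frac14},
\qquad d_1(0,y)\le C_0\ \text{ for }|y|\le2.
$$
\end{thm}

We need two known facts about the distance function, see
\cite[Corollary 3.3]{ST} and \cite[Lemma 8.3]{Perelman}.

\begin{lma}\label{l-distance}
There is $\beta(n)>0$ with the following property. Let $g(t)$, $t\in[0,1]$, be a
Ricci flow on $N^n$ with $|\Rm|\le1/t$, and let $B_0(x_0,r)\Subset N$. Put
$\rho(x,t)=d_t(x_0,x)+\beta\sqrt t$. Then
\begin{enumerate}
\item[(i)] $\{\rho(\cdot,t)<r\}\subset B_0(x_0,r)$;
\item[(ii)] $\heat\rho\ge0$ in the barrier sense where $t>0$, $\rho<r$ and
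$d_t(x_0,\cdot)>\sqrt t$.
\end{enumerate}
\end{lma}

As usual, $\rho$ may be treated as smooth when the maximum principle is
applied. The next lemma is a scalar form of \cite[Theorem 3.2]{LT}, and its
proof uses the same method; compare also \cite{LT2}.

\begin{lma}\label{l-mp}
For $\Theta>0$ there is $r_0(n,\Theta)$ such that the following holds in the
setting of Lemma \ref{l-distance} if $r\ge r_0$. Let $f\le1$ be smooth on
$N\times[0,1]$, with $f(\cdot,0)<0$ and
$$
\heat f\le\frac\Theta tf\qquad\text{wherever }f>0.
$$
Then $f(x_0,t)\le\exp(-\sqrt{r/t})$ for $0<t\le1$.
\end{lma}

\begin{proof}
Fix a smooth nondecreasing function $\phi$ on $[0,\frac12)$ which vanishes on
$[0,\frac14]$ and equals $(\frac12-s)^{-2}$ near $\frac12$. Then
$(\phi')^2+|\phi''|\le C(1+\phi)^3$. On $\{\rho<r/2,\ t>0\}$ let
$$
\psi=\exp\big(\phi(\rho/r)-\theta\big),\qquad\theta=\sqrt{r/t}.
$$
Take $r_0>4(\beta+1)$. Then $\psi(x_0,t)=e^{-\theta}$, and it suffices to prove
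$f<\psi$.

For small $t$ we have $f<0$ on $B_0(x_0,r)$. Also $\psi\to\infty$ as
$\rho\to r/2$. So if the assertion fails, there is a first time $t>0$ and a point
at which $f=\psi$. There $\heat(f-\psi)\ge0$. Moreover $\psi=f\le1$, which means
$\phi\le\theta$. This bounds the error caused by the cutoff. By Lemma
\ref{l-distance}(ii) and $\theta\ge\sqrt r\ge1$,
$$
\frac\Theta t\ge\frac1\psi\heat\psi
\ge\frac\theta{2t}-\frac{C(1+\theta)^3}{r^2}
\ge\frac\theta t\Big(\frac12-\frac{8C}r\Big).
$$
The right side is at least $\sqrt r/(4t)$ for large $r$. This is a contradiction
if $r_0$ is large enough.
\end{proof}

Coordinates which solve the heat equation along a Ricci flow were used in
Deruelle-Schulze-Simon \cite{DSS}, and they are a local form of the DeTurck
gauge. The square of their distortion is a subsolution where it is small, as in
Simon \cite{Simon}; see also Lee \cite{Lee}. Where it is not small we shall only
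have a crude bound of order $1/t$, and Lemma \ref{l-mp} absorbs this.

\begin{proof}[Proof of Theorem \ref{t-local}]
We take $A_0$ large and $\eta_0<1$ small as needed. Let $u=(u^1,\dots,u^n)$ solve
$$
\heat u=0\ \text{ in }D_A\times(0,1],\qquad
u(x,t)=x\ \text{ if }t=0\text{ or }|x|=A.
$$
Then $|u^i|\le A$, and $u$ is smooth on $D_A\times[0,1]$. Let
$G^{ik}=\la\nabla u^i,\nabla u^k\ra$. The Bochner formula along the Ricci flow
gives
\begin{equation}\label{e-G}
\heat G^{ik}=-2\la\nabla^2u^i,\nabla^2u^k\ra.
\end{equation}

\medskip\noindent{\bf Step 1:} {\it Crude estimates.}
Let $x_0\in D_{A/2}$, so that $B_0(x_0,A/4)\Subset D_A$. Let $\chi$ be a fixed
nonincreasing cutoff function of $\rho/A$, equal to $1$ for $\rho\le A/16$ and to
$0$ for $\rho\ge A/8$. Then $|\nabla\chi|^2\le CA^{-2}$ and
$\heat\chi^2\le CA^{-2}$. By \eqref{e-G} and the Cauchy-Schwarz inequality,
$$
\heat\big(\chi^2|\nabla u^i|^2\big)\le C_1A^{-2}|\nabla u^i|^2.
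$$
Since $\heat(u^i)^2=-2|\nabla u^i|^2$, the function
$\chi^2|\nabla u^i|^2+C_1A^{-2}(u^i)^2$ is a subsolution. It is therefore at most
$2+C_1$. Hence $|\nabla u|\le C$ on $D_{A/2}\times[0,1]$.

For $x\in D_{A/4}$ and $t>0$ we have $B_t(x,\sqrt t)\subset D_{A/2}$ by Lemma
\ref{l-distance}. On the time interval $[t/2,t]$, hypothesis (ii) and Shi's
estimates \cite{Shi} give scaling invariant bounds for all derivatives of the
curvature there. Pull back by the exponential map of $g(t)$ and apply interior
estimates to the linear parabolic system satisfied by $du$. We obtain
\begin{equation}\label{e-crude}
|\nabla^ku|\le Ct^{\frac{1-k}2}\quad\text{on }D_{A/4}\times(0,1],
\qquad1\le k\le4.
\end{equation}
Integrating $\partial_tu=\Delta u$ in time gives
\begin{equation}\label{e-move}
|u(x,t)-x|\le C_2\quad\text{on }D_{A/4}\times[0,1].
\end{equation}

\medskip\noindent{\bf Step 2:} {\it The distortion stays small.}
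Write $\|\cdot\|$ for the Euclidean norm of a matrix. By \eqref{e-G},
\begin{equation}\label{e-dist}
\heat\|G-I\|^2\le-2|\nabla G|^2+4\|G-I\|\,|\nabla^2u|^2.
\end{equation}
The identity
$$
2\nabla^2u^l(\nabla u^i,\nabla u^k)
=\la\nabla u^i,\nabla G^{kl}\ra+\la\nabla u^k,\nabla G^{il}\ra
-\la\nabla u^l,\nabla G^{ik}\ra
$$
shows that
\begin{equation}\label{e-hess}
|\nabla^2u|\le C|\nabla G|\quad\text{wherever }\|G-I\|\le\tfrac12.
\end{equation}
So there is $\e_0(n)>0$ such that the right side of \eqref{e-dist} is nonpositive
where $\|G-I\|\le\e_0$. By \eqref{e-crude} it is at most $C/t$ everywhere on
$D_{A/4}\times(0,1]$, and $\|G-I\|^2\le C_3$ there.

Assume $4n\eta_0^2\le\e_0^2$, and put
$$
f=C_3^{-1}\big(\|G-I\|^2-2n\eta^2\big).
$$
Then $f\le1$, and $f(\cdot,0)<0$ by hypothesis (i). Where $\|G-I\|>\e_0$ we have
$f\ge\e_0^2/(2C_3)$. Thus for some $\Theta(n)$,
$$
\heat f\le\frac\Theta tf\qquad\text{wherever }f>0.
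$$
Apply Lemma \ref{l-mp} with $N=D_{A/4}$, $x_0\in D_{A/8}$ and $r=A/16$. This gives
\begin{equation}\label{e-small}
\|G-I\|\le\zeta:=C\big(\eta+e^{-\sqrt A/8}\big)
\quad\text{on }D_{A/8}\times[0,1].
\end{equation}
By the choice of $A_0$ and $\eta_0$, we may assume that $\zeta$ is small.

\medskip\noindent{\bf Step 3:} {\it The curvature.}
We work at $t=1$ in $B_1(0,1)\subset D_{A/8}$. For a tensor $W$, Taylor's formula
along geodesics of length $h$ gives
$|\nabla W|\le C(h^{-1}\sup|W|+h\sup|\nabla^2W|)$. Take $W=G-I$ and
$h=\zeta^{1/2}$. By \eqref{e-crude}, \eqref{e-hess} and \eqref{e-small},
$|\nabla^2u|\le C\zeta^{1/2}$ on $B_1(0,\frac12)$. Next take $W=\nabla^2u$ and
$h=\zeta^{1/4}$ to get $|\nabla^3u|(0,1)\le C\zeta^{1/4}$. The vectors $\nabla u^i$
are almost orthonormal, so the Ricci identity yields
$|\Rm|(0,1)\le C\zeta^{1/4}$.

\medskip\noindent{\bf Step 4:} {\it The distance.}
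Let $|y|\le2$, and let $\sigma_t$ be the Euclidean segment from $u(0,t)$ to
$u(y,t)$. By \eqref{e-small}, $u(\cdot,t)$ is a local diffeomorphism on $D_{A/8}$
whose local inverses increase lengths by a factor at most $2$. By
\eqref{e-move}, any lift of a part of $\sigma_t$ starting at $0$ stays in
$\{|x|\le2+2C_2\}\Subset D_{A/8}$. So all of $\sigma_t$ has such a lift, and its
endpoint $z_t$ is continuous in $t$. We have $z_0=y$ and $u(z_t,t)=u(y,t)$. The
implicit function theorem gives $z_t=y$ for all $t$. Hence
$d_1(0,y)\le2(2+2C_2)$.
\end{proof}

\section{existence of Ricci flow}

Theorems \ref{t-flat} and \ref{t-flow} will follow from Theorem \ref{t-chart} and
the next result. It may be viewed as a version of Simon's theorem on $C^0$
metrics \cite{Simon} in which the Euclidean reference metrics exist only in
noninjective charts.

\begin{thm}\label{t-exist}
For $n\ge2$ and $0<\alpha\le\frac12$ there are $\eta_1(n,\alpha)>0$ and
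$T_1(n,\alpha)>0$ with the following property. Let $(M^n,g_0)$ be complete and
have an $\eta_1$-chart of radius $s$ at every point. Then there is a complete
Ricci flow $g(t)$ on $M\times[0,T_1s^2]$ with $g(0)=g_0$ and
$|\Rm(g(t))|\le\alpha/t$. If $M$ is closed, then also
\begin{equation}\label{e-diam}
d_t(x,y)\le C_0\sqrt t\quad\text{whenever }d_0(x,y)\le\sqrt t,
\end{equation}
where $C_0=C_0(n)$ is the constant in Theorem \ref{t-local}.
\end{thm}

\begin{proof}
Fix $\eta\le\eta_0$ and $A\ge A_0$ so that
$C_0(\eta+e^{-\sqrt A/8})^{1/4}\le\alpha$.

\medskip\noindent{\bf Case 1:} {\it $g_0$ has bounded curvature and has
$\eta$-charts of radius $s$.}
By \cite{Shi} there is a complete flow with bounded curvature for a short time,
and it can be continued as long as the curvature stays bounded. Suppose that it
exists and satisfies $|\Rm|\le1/t$ on $(0,t_0]$, where $t_0\le s^2/(4A^2)$. This is
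true for small $t_0$. Let $\Phi$ be a chart at $x$ and put
$\Phi_0(y)=\Phi(\sqrt{t_0}\,y)$. Theorem \ref{t-local} applies to the flow
$t_0^{-1}\Phi_0^*g(t_0t)$ and gives
$$
|\Rm|(x,t_0)\le\frac\alpha{t_0}\le\frac1{2t_0}.
$$
By the doubling time estimate, the flow and the bound $|\Rm|\le1/t$ extend beyond
$t_0$ by a definite fraction of $t_0$. Hence the flow exists on
$[0,s^2/(4A^2)]$ and satisfies $|\Rm|\le\alpha/t$ there.

If $d_0(x,y)\le\sqrt{t_0}$, lifting a minimal geodesic shows that $y=\Phi_0(y')$
with $|y'|\le2$. A local isometry does not increase distances, so \eqref{e-diam}
follows from Theorem \ref{t-local}. This settles the case of closed $M$.

\medskip\noindent{\bf Case 2:} {\it $M$ is noncompact.}
We use a conformal completion as in \cite[\S2]{LT}, which builds on
\cite{Topping,Hochard,He}. By scaling let $s=1$, and put $\eta_1=\eta/3$. Choose a
smooth proper function $\sigma\ge0$ on $M$ with $|\nabla\sigma|\le1$. Choose a
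smooth $\chi:\R\to\R$ with $0\le\chi'\le1$, $\chi(a)=a$ for $a\le\frac12$ and
$\chi(a)=1$ for $a\ge2$. For integers $k$ let
$$
U_k=\{\sigma<k\},\qquad w=\chi(k-\sigma),\qquad h_k=w^{-2}g_0\ \text{ on }U_k.
$$
The function $w$ is $1$-Lipschitz and vanishes on $\partial U_k$, so $h_k$ is
complete. Its curvature is bounded by
$C(w^2|\Rm(g_0)|+w|\nabla^2w|+|\nabla w|^2)$, which is bounded because
$\overline{U_k}$ is compact. Also $h_k=g_0$ on $U_{k-2}$.

Let $x\in U_k$, put $w_0=w(x)\in(0,1]$, and let $\Phi$ be an $\eta_1$-chart of
$g_0$ at $x$. For $s'<\frac12$ we have $|w-w_0|\le2s'w_0$ on $\Phi(D_{s'w_0})$.
Hence for some $s'=s'(\eta)>0$, the map $y\mapsto\Phi(w_0y)$ is an $\eta$-chart of
radius $s'$ for $h_k$. By Case 1, applied to each component, $h_k$ starts a
complete flow with bounded curvature on $[0,T_1]$ which satisfies
$|\Rm|\le\alpha/t$. Here $T_1=(s')^2/(4A^2)$ is independent of $k$.

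For such flows, \cite[Corollary 3.2]{Chen} states that
$|\Rm|(x,t)\le C(n)r^{-2}$ whenever $|\Rm|\le r^{-2}$ on $B_0(x,r)$ at time $0$.
With the local derivative estimates of Shi, this gives bounds of all orders on
compact subsets of $M\times[0,T_1]$, uniformly for large $k$. A subsequence
converges to a Ricci flow on $M\times[0,T_1]$ with $g(0)=g_0$ and
$|\Rm|\le\alpha/t$. It is complete by Lemma \ref{l-distance}(i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-flow}]
We may assume $\alpha\le\frac12$. Let $\e=\e(n,\Lambda,\eta_1)$ be given by Theorem
\ref{t-chart}. Then there is an $\eta_1$-chart of radius $c_0$ at every point, and
Theorem \ref{t-exist} applies with $T=T_1c_0^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-flat}]
Choose $\alpha=\alpha(n)\le\frac12$ so that $C_0^2\alpha$ is less than the constant
in the theorem of Gromov and Ruh. Let $\eta_1,T_1$ be given by Theorem
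\ref{t-exist}, and fix $r=r(n)\ge2$ with $T_1c_0^2r^2\ge1$. Since $\diam(M)\le1$,
we have $B(x,r)=M$ for every $x$. Suppose
$$
\fint_M|\Rm|\le r^{-2}\e(n,\Lambda r^2,\eta_1),
$$
where $\e(\cdot,\cdot,\cdot)$ is the constant in Theorem \ref{t-chart}. Then there
is an $\eta_1$-chart of radius $c_0r$ at every point. By Theorem \ref{t-exist} the
Ricci flow exists on $[0,1]$, and
$$
|\Rm(g(1))|\le\alpha,\qquad\diam(M,g(1))\le C_0.
$$
So $g(1)$ is almost flat, and $M$ is diffeomorphic to an infranilmanifold by
\cite{Gromov,Ruh}.
\end{proof}

\end{document}
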